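\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{concl}{Conclusion}[section]

\newcommand{\dfc}{\operatorname{def}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Temp}{\operatorname{Temp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\re}{\operatorname{Re}}

\title{\textbf{Rigid unitary representations of $GL(n)$ and central values of gamma factors}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a local field of characteristic zero. We compute the uniform distance between any two irreducible unitary representations of $GL(n,F)$, up to constants depending only on $n$, in terms of Rankin-Selberg gamma factors at $1/2$. From this we deduce which of these representations are rigid in the sense of Burger, Ozawa and Thom: they are the products of Speh representations of pairwise distinct lengths. The appendix determines the restriction of a Speh representation to the stabiliser of two vectors.
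\end{abstract}

\section*{Introduction}

For two unitary representations $\pi$ and $\pi'$ of a group $G$ on the same Hilbert space, put $\|\pi-\pi'\|=\sup_{g\in G}\|\pi(g)-\pi'(g)\|$. The infimum of this number when $\pi'$ runs through an equivalence class is the uniform distance $d(\pi,\pi')$. Following Burger, Ozawa and Thom (\cite{BOT}, Section 4), one calls $\pi$ rigid if every $\pi'$ with $\|\pi-\pi'\|$ small enough is equivalent to $\pi$. One calls it strongly rigid if moreover the equivalence can be chosen to tend to the identity as $\|\pi-\pi'\|$ tends to zero. These notions come from the uniqueness question for Kazhdan's approximation of almost representations by true ones (\cite{Ka}).

By a theorem of Johnson, all unitary representations of an amenable group are strongly rigid. It is shown in \cite{BOT} that so are the finite dimensional representations of any group, whereas the family of Pytlik and Szwarc (\cite{PS}) deforms the regular representation of a free group. More recent constructions of deformations can be found in \cite{GT}, and in \cite{Dix} in connection with Dixmier's problem.

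These results leave open the problem of deciding which irreducible representations of a given non amenable group are rigid, and more generally of computing $d$ on its unitary dual. For semisimple groups, the closest results that we know are the analytic families of uniformly bounded representations built by Kunze and Stein (\cite{KS}) and by Stein (\cite{St}). By Cauchy's inequalities, they give uniformly continuous deformations of the principal series of $SL(n,\mathbb{C})$ and of a degenerate series of $SL(2k,\mathbb{C})$. They give no lower bound for $d$.

In this article we solve the problem for $GL(n,F)$, for every $n$ and every local field $F$ of characteristic zero, archimedean or not. An irreducible unitary representation of this group is a product of Speh representations $u(\tau_k,k)$, one for each length $k$, with $\tau_k$ generic. We prove in Theorem \ref{main} that $d(\pi,\pi')$ is comparable to the largest of the numbers $|\gamma(1/2,\tau_k\times\sigma,\psi)-\gamma(1/2,\tau'_k\times\sigma,\psi)|$, where $\sigma$ is tempered, provided that $\tau_k$ and $\tau'_k$ have the same degree and central character for all $k$. If they do not, $d(\pi,\pi')$ is bounded from below. The constants depend only on $n$.

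As a first application, we describe in Theorem \ref{topology} the topology defined by $d$. As a second one, we classify in Theorem \ref{rigid} the rigid irreducible unitary representations, and we find that they are all strongly rigid. We also obtain, in Corollary \ref{regular}, that the regular representation of $PGL(n,F)$ is at distance zero from a direct sum of irreducible representations.

The proof rests on the theorem of Bernstein and Baruch that irreducible unitary representations remain irreducible on the mirabolic subgroup, and on the local functional equation. We borrow three ideas. Realising a whole family on one space, with a fixed action of the mirabolic subgroup, is the method of \cite{KS}. Reading the gamma factor as the operator which compares the actions of two opposite mirabolic subgroups is due to Gelfand and Kazhdan (\cite{GK}, see also \cite{Of}). Correcting an almost intertwining operator by an average over an amenable subgroup is Johnson's argument.

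In the appendix (Section \ref{appendix}), we compute in Theorem \ref{twovectors} the restriction of a Speh representation to the stabiliser of two vectors. This is used in Section \ref{distance} to go beyond generic representations.

\section{Preliminaries}

Unless the contrary is stated, a representation is a continuous unitary representation on a separable Hilbert space, and $\Ind$ is unitary induction. Let $\pi$ and $\pi'$ be representations of a group $L$, and $T$ a bounded operator from the space of $\pi$ to that of $\pi'$. We put
$$g\cdot T=\pi'(g)T\pi(g)^{-1},\qquad \dfc_L(T)=\sup_{g\in L}\|g\cdot T-T\|.$$
The function $g\mapsto\|g\cdot T-T\|$ is subadditive and lower semicontinuous. The seminorm $\dfc_L$ is $L$-invariant, is at most $2\|T\|$, and is lower semicontinuous for the weak operator topology. On unitary operators, it is unchanged by inversion and subadditive for composition.

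\begin{df}
The uniform distance $d(\pi,\pi')$ is the infimum of $\dfc_L(T)$ over the unitary operators $T$. It is equal to $2$ if the two spaces have different dimensions.
\end{df}

If $\pi$ and $\pi'$ have distinct central characters, then $d(\pi,\pi')\geq\sqrt3$, because a non trivial subgroup of the circle has an element at distance at least $\sqrt 3$ from $1$. Induction does not increase $d$. Indeed, a Borel section realises the two induced representations on spaces $L^2(X)\otimes H$ and $L^2(X)\otimes H'$ by means of the same cocycle, and the defect of $1\otimes T$ is at most that of $T$.

From now on $F$ is a local field of characteristic zero, $|\ |$ is its normalised absolute value, and $\psi$ is a non trivial character of $F$. We write $G_n$ for $GL(n,F)$, and we embed $G_j$ in the upper left corner of $G_n$ for $j\leq n$. The group $G_n$ acts on the right on the space $F^n$ of row vectors, with basis $e_1,\dots,e_n$. We write $N_n$ for the upper unitriangular subgroup, $\nu$ for the character $|\det|$, and $\times$ for normalised parabolic induction. By what precedes,
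\begin{equation}\label{product}
d(\pi_1\times\pi_2,\pi_1'\times\pi_2')\leq d(\pi_1,\pi_1')+d(\pi_2,\pi_2').
\end{equation}

The mirabolic subgroup $P_n=G_{n-1}\ltimes V_n$ is the stabiliser of $e_n$, and $D_n=G_{n-2}\ltimes M_n$ is the subgroup fixing both $e_{n-1}$ and $e_n$. Their unipotent radicals $V_n$ and $M_n$ are abelian. If $\sigma$ is a representation of $G_{n-1}$, we write $\Psi(\sigma)$ for its inflation to $P_n$. For representations $\rho$ of $P_{n-1}$ and $\kappa$ of $D_{n-2}$, we put
$$\Phi(\rho)=\Ind_{P_{n-1}V_n}^{P_n}\big(\rho\otimes\psi(x_{n-1,n})\big),\qquad
\Xi(\kappa)=\Ind_{D_{n-2}M_n}^{D_n}\big(\kappa\otimes\psi(x_{n-3,n-1}+x_{n-2,n})\big).$$
In both cases, the inducing subgroup is the full stabiliser of the indicated character of the radical.

If $\delta$ is an irreducible representation of $G_r$ which is square integrable (modulo the centre), the Speh representation $u(\delta,k)$ of length $k$ is the Langlands quotient of $\delta\nu^{(k-1)/2}\times\dots\times\delta\nu^{(1-k)/2}$. A generic irreducible unitary representation has the form
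\begin{equation}\label{generic}
\tau=\delta_1\nu^{\alpha_1}\times\dots\times\delta_t\nu^{\alpha_t},\qquad -1/2<\alpha_i<1/2,
\end{equation}
with $\delta_i$ square integrable of $G_{r_i}$, where the factors with non zero exponent come in pairs $\delta\nu^{\alpha}\times\delta\nu^{-\alpha}$. Every such product is irreducible, generic and unitary. We put $u(\tau,k)=u(\delta_1,k)\nu^{\alpha_1}\times\dots\times u(\delta_t,k)\nu^{\alpha_t}$. Its central character is the $k$-th power of that of $\tau$. We allow $\tau$ to be the trivial representation of $G_0$, which is also the value of $u(\tau,0)$. We recall the following two theorems.

\begin{thm}[\cite{T1}, \cite{V}, \cite{T2}]\label{dual}
The irreducible unitary representations of $G_n$ are the products $\pi=u(\tau_1,1)\times\dots\times u(\tau_n,n)$, with $\tau_k$ a generic irreducible unitary representation of $G_{n_k}$, $n_k\geq0$ and $\sum kn_k=n$. The $\tau_k$ are determined by $\pi$.
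\end{thm}

We call the $\tau_k$ the generic components of $\pi$.

\begin{thm}[\cite{Be}, \cite{T1} for $p$-adic $F$; \cite{Ba}, \cite{Sa}, \cite{SS}, \cite{AGS} for archimedean $F$]\label{kirillov}
With the same notation, the restriction of $\pi$ to $P_n$ is irreducible and equivalent to $\Phi^{h-1}\Psi(\pi^-)$, where $h=\sum n_k$ and $\pi^-=u(\tau_2,1)\times\dots\times u(\tau_n,n-1)$.
\end{thm}

Let $\tau$ be a generic irreducible unitary representation of $G_m$, with $m\geq2$, and let $\sigma$ belong to the set $\Temp(G_{m-1})$ of irreducible tempered representations. The Rankin-Selberg factor
$$\gamma(s,\tau\times\sigma,\psi)=\epsilon(s,\tau\times\sigma,\psi)L(1-s,\tau^\vee\times\sigma^\vee)/L(s,\tau\times\sigma)$$
of \cite{JPS} and \cite{J} is that of the tensor product of the Langlands parameters (\cite{HT} and \cite{He} in the $p$-adic case). By (\ref{generic}), the two $L$-factors have no pole at $1/2$. As $\tau$ and $\sigma$ are unitary, the number $\gamma_\tau(\sigma)=\gamma(1/2,\tau\times\sigma,\psi)$ has absolute value one.

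\begin{df}
Let $\tau$ and $\tau'$ be generic irreducible unitary representations of $G_m$ and $G_{m'}$. If $m\neq m'$ or if the central characters differ, we put $d_\gamma(\tau,\tau')=2$. Otherwise we put $d_\gamma(\tau,\tau')=0$ for $m\leq1$, and
$$d_\gamma(\tau,\tau')=\sup_{\sigma\in\Temp(G_{m-1})}|\gamma_\tau(\sigma)-\gamma_{\tau'}(\sigma)|\qquad\text{for } m\geq2.$$
\end{df}

When the degrees and the central characters agree, the quotient $\gamma_\tau/\gamma_{\tau'}$ does not depend on $\psi$, so neither does $d_\gamma$.

Let $X$ be the space $L^2(N_{m-1}\backslash G_{m-1},\psi)$, which is also the space of $\Ind_{N_m}^{P_m}(\psi)$. For $W$ in the Whittaker model $\mathcal{W}(\tau,\psi)$, put $R_\tau W(g)=W(\diag(g,1))$. The standard bounds for Whittaker functions (\cite{BP1}, Section 2.6) and (\ref{generic}) give an $\eta>0$ such that, for all $N$,
$$|R_\tau W(ak)|\leq C_{W,N}\,\Delta(a)^{1/2}|\det a|^{\eta}\prod_{i=1}^{m-1}(1+|a_i/a_{i+1}|)^{-N}.$$
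Here $a=\diag(a_1,\dots,a_{m-1})$, $a_m=1$, $k$ lies in the standard maximal compact subgroup, and $\Delta$ is the modulus of the Borel subgroup of $G_{m-1}$. Thus $R_\tau W$ lies in the Harish-Chandra Schwartz subspace of $X$. Once the scalar product of $\tau$ is suitably scaled, $R_\tau$ extends to a $P_m$-equivariant unitary operator from $\tau$ onto $X$ (\cite{JS1}, \cite{Be}, \cite{Ba}).

Let $w_m$ be the antidiagonal permutation matrix, and put $\widetilde W(g)=W(w_m{}^tg^{-1})$. This function belongs to $\mathcal{W}(\tau^\vee,\psi^{-1})$. By the above bound, both sides of the local functional equation converge absolutely at $s=1/2$, where it reads as follows.

\begin{thm}[\textbf{Functional equation}, \cite{JPS}, \cite{J}]\label{FE}
Let $\sigma\in\Temp(G_{m-1})$ have central character $\omega_\sigma$. For $W\in\mathcal{W}(\tau,\psi)$ and $W'\in\mathcal{W}(\sigma,\psi^{-1})$, one has
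$$\int_{N_{m-1}\backslash G_{m-1}}\widetilde W(\diag(g,1))\widetilde{W'}(g)\,dg=\omega_\sigma(-1)^{m-1}\gamma_\tau(\sigma)\int_{N_{m-1}\backslash G_{m-1}}W(\diag(g,1))W'(g)\,dg.$$
\end{thm}

We will also use the Whittaker-Plancherel theorem (\cite{W}, Chapter 15, and \cite{De}; see \cite{BP2} for a uniform treatment). It identifies $X$ with the direct integral of the $\sigma\in\Temp(G_{m-1})$, with multiplicity one. The measure is equivalent to Lebesgue measure on each family obtained by twisting the inducing square integrable data by unitary powers of $\nu$. The component at $\sigma$ of a Schwartz function $f$ is given by the integrals $\int f\,\overline{W'}$, for $W'\in\mathcal{W}(\sigma,\psi)$.

The last preliminary is a form of the stability of gamma factors.

\begin{LM}\label{stability}
If the generic irreducible unitary representations $\tau$ and $\tau'$ of $G_m$ have the same central character, then $1$ lies in the closure of the set of values of $\gamma_\tau/\gamma_{\tau'}$.
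\end{LM}

\begin{proof}
For $\sigma=\chi\times\dots\times\chi$, with $\chi$ a unitary character, one has $\gamma_\tau(\sigma)=\gamma(1/2,\tau\otimes\chi,\psi)^{m-1}$. If $F$ is $p$-adic and $\chi$ is sufficiently ramified, this is equal to $\gamma_{\tau'}(\sigma)$ by \cite{JS2}.

If $F$ is archimedean, take $\psi(x)=\exp(2\pi i\operatorname{Tr}_{F/\mathbb{R}}x)$ and $\chi=|\ |^{iy}$. Let $\delta$ be a square integrable representation of $G_r$ which is trivial on positive scalars, and let $\lambda\in\mathbb{C}$. Stirling's formula gives
$$\gamma(1/2+iy,\delta\nu^\lambda,\psi)\sim(y/2\pi)^{-r[F:\mathbb{R}]\lambda}\,\gamma(1/2+iy,1,\psi)^r\qquad(y\to+\infty).$$
Now $\tau$ is a product of such representations $\delta\nu^\lambda$, and the sum of the numbers $r\lambda$ is determined by its central character. Hence $\gamma_\tau(\sigma)/\gamma_{\tau'}(\sigma)$ tends to $1$.
\end{proof}

\section{Gamma factors and the uniform distance}\label{distance}

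We first check that Mackey's description of intertwining operators remains approximately valid for operators with small defect.

\begin{LM}\label{mackey}
Let $(I,L_0,L)$ be $(\Phi,P_{n-1},P_n)$ or $(\Xi,D_{n-2},D_n)$. Let $\kappa$ and $\kappa'$ be representations of $L_0$, let $T$ be a bounded operator from $I(\kappa)$ to $I(\kappa')$, and put $\varepsilon=\dfc_L(T)$. There is a bounded operator $T_0$ from $\kappa$ to $\kappa'$, with $\dfc_{L_0}(T_0)\leq\varepsilon$, such that:
\begin{description}
\item[a)] if $\kappa=\kappa'$, then $\|T-c\|\leq\|T_0-c\|+2\varepsilon$ for every scalar $c$;
\item[b)] if $T$ is unitary and $\varepsilon<1/2$, then $T_0$ is within $2\varepsilon$ of a unitary operator.
\end{description}
In particular $d(\kappa,\kappa')\leq5\,d(I(\kappa),I(\kappa'))$.
\end{LM}

\begin{proof}
Let $V$ be the unipotent radical of $L$, and $\chi$ the character of $V$ which defines $I$. By the Markov-Kakutani theorem, the weakly closed convex hull of $V\cdot T$ contains an operator $T_1$ fixed by $V$. It satisfies
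$$\|T_1\|\leq\|T\|,\qquad\|T_1-T\|\leq\varepsilon,\qquad\dfc_L(T_1)\leq\varepsilon.$$
View the induced spaces as spaces of functions on $L$. An element $v$ of $V$ acts by multiplication by $g\mapsto\chi(gvg^{-1})$. These functions separate the points of $L_0V\backslash L$, so they generate $L^\infty(L_0V\backslash L)$. Hence $T_1$ is decomposable: $(T_1f)(g)=A(g)f(g)$, for a bounded weakly measurable function $A$ such that $A(lg)=l\cdot A(g)$ for $l\in L_0$.

For $x\in L$, the operator $x\cdot T_1$ is given by $g\mapsto A(gx)$. So $\|A(gx)-A(g)\|\leq\varepsilon$ for almost all $g$. By Fubini's theorem, $\|A(g')-A(g)\|\leq\varepsilon$ for almost all pairs $(g,g')$. Choose a probability measure $\mu$ on $L$ in the class of Haar measure, and put $T_0=\int A(g)\,d\mu(g)$. Then $\|A(g)-T_0\|\leq\varepsilon$ almost everywhere. As $l\cdot T_0=\int A(lg)\,d\mu(g)$, we get $\dfc_{L_0}(T_0)\leq\varepsilon$. Assertion a) follows because $\|T_1-c\|$ is the essential supremum of $\|A(g)-c\|$.

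In case b), $T_1$ is an invertible contraction whose inverse has norm at most $(1-\varepsilon)^{-1}$. The same is then true of almost every $A(g)$. So $T_0$ is an invertible contraction whose inverse has norm at most $(1-2\varepsilon)^{-1}$, and its unitary polar factor is within $2\varepsilon$ of it. This factor has defect at most $5\varepsilon$, which gives the last inequality when $d(I(\kappa),I(\kappa'))<1/2$. Otherwise the inequality is trivial, since $d\leq2$.
\end{proof}

\begin{LM}\label{unique}
Let $\pi$ be an irreducible unitary representation of $G_n$. Suppose that $L$ is conjugate to $P_n$ or to ${}^tP_n$, or that $\pi=u(\tau,k)$ with $k\geq2$ and $L$ is conjugate to $D_n$. Then every bounded operator $T$ on the space of $\pi$ is within $2n\dfc_L(T)$ of a scalar. If $T_1$ and $T_2$ are unitary operators from $\pi$ to another representation of $L$, there is a scalar $c$ of absolute value one such that
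\begin{equation}\label{near}
\|T_2-cT_1\|\leq4n\big(\dfc_L(T_1)+\dfc_L(T_2)\big).
\end{equation}
\end{LM}

\begin{proof}
Say that a representation has constant $C$ if every operator $T$ on its space is within $C\dfc(T)$ of a scalar. A one dimensional representation has constant $0$. A constant for a subgroup is a constant for the group, and inflation preserves constants. By Lemma \ref{mackey} a), the functors $\Phi$ and $\Xi$ add at most $2$ to a constant.

The case $L=P_n$ now follows from Theorem \ref{kirillov} by induction on $n$. The case $L=D_n$ then follows from Theorem \ref{twovectors}. For the other groups $L$, compose $\pi$ with an automorphism of $G_n$.

Finally, apply the first assertion to $T_1^{-1}T_2$. If a scalar is within $a$ of a unitary operator, its absolute value is within $a$ of $1$. This gives (\ref{near}).
\end{proof}

Now let $\pi$ and $\pi'$ be irreducible unitary representations of $G_n$ with $d(\pi,\pi')<5^{-n}$. Let $h\leq h'$ be the integers attached to them by Theorem \ref{kirillov}. Applying Lemma \ref{mackey} $h-1$ times, we get
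$$d\big(\Psi(\pi^-),\Phi^{h'-h}\Psi(\pi'^-)\big)\leq5^{h-1}d(\pi,\pi')<1.$$
Averaging a unitary operator of defect less than $1$, as in the proof of that lemma, we find a non zero operator which intertwines the two actions of $V_{n-h+1}$. This group acts trivially in the first representation, and has no fixed vector in the second one if $h'>h$. We thus obtain:

\begin{prop}\label{adduced}
If $d(\pi,\pi')<5^{-n}$, then $\pi^-$ and $\pi'^-$ are representations of the same group, and $d(\pi^-,\pi'^-)\leq5^nd(\pi,\pi')$.
\end{prop}

We turn to generic representations. Let $\tau$ be a generic irreducible unitary representation of $G_m$, with $m\geq2$. For $W\in\mathcal{W}(\tau,\psi)$ and $g\in G_{m-1}$, put
$$R'_\tau W(g)=\widetilde W(\diag(w_{m-1}{}^tg^{-1},1)).$$
This is again a Schwartz function in $X$. The map $W\mapsto\widetilde W$ changes translation by $g$ into translation by ${}^tg^{-1}$. Hence $R'_\tau$ intertwines the restriction of $\tau$ to ${}^tP_m$ with a unitary action of ${}^tP_m$ on $X$ which does not depend on $\tau$.

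After the change of variable $g\mapsto w_{m-1}{}^tg^{-1}$, the left hand side in Theorem \ref{FE} becomes the integral of $R'_\tau W\cdot W'$. By the Whittaker-Plancherel theorem, this means that $R'_\tau=\Gamma_\tau R_\tau$, where $\Gamma_\tau$ multiplies the component at $\sigma^\vee$ by $\omega_\sigma(-1)^{m-1}\gamma_\tau(\sigma)$. In particular $R'_\tau$ is unitary.

Let $\tau'$ be a second such representation of $G_m$, with the same central character as $\tau$, and put
$$U=R_{\tau'}^{-1}R_\tau,\qquad U'=(R'_{\tau'})^{-1}R'_\tau.$$
These operators are unitary. The first intertwines the actions of $P_m$, and the second those of ${}^tP_m$. As $\gamma_\tau(\sigma)$ is continuous in the twisting parameters of $\sigma$, for every scalar $c$ one has
\begin{equation}\label{multiplier}
\|U'-cU\|=\|\Gamma_{\tau'}^{-1}\Gamma_\tau-c\|=\sup_\sigma|\gamma_\tau(\sigma)/\gamma_{\tau'}(\sigma)-c|.
\end{equation}

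\begin{prop}\label{gen}
With this notation, $\dfc_{G_m}(U)\leq2\,d_\gamma(\tau,\tau')$ and $d_\gamma(\tau,\tau')\leq8m\dfc_{G_m}(U)$.
\end{prop}

\begin{proof}
A matrix $g$ with $g_{m,m}\neq0$ can be written $pzp'$, with $p\in P_m$, $z$ central and $p'\in{}^tP_m$. Since $p$ and $z$ fix $U$, and $p'$ fixes $U'$, we have
$$\|g\cdot U-U\|\leq\|p'\cdot U-U\|\leq2\|U-U'\|=2\,d_\gamma(\tau,\tau').$$
Such matrices are dense, so the first inequality follows by lower semicontinuity.

Inequality (\ref{near}) for $L={}^tP_m$ gives a scalar $c$ with $\|U'-cU\|\leq4m\dfc_{G_m}(U)$. By (\ref{multiplier}) and Lemma \ref{stability}, $|1-c|$ satisfies the same bound. The second inequality follows.
\end{proof}

For Speh representations of length at least two, no further functional equation is needed.

\begin{prop}\label{speh}
Let $\tau$ and $\tau'$ be as above, let $k\geq2$, and put $n=mk$. Then
$$d\big(u(\tau,k),u(\tau',k)\big)\leq(16n+2)\,d\big(u(\tau,k-1),u(\tau',k-1)\big).$$
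\end{prop}

\begin{proof}
Let $\varepsilon>d(u(\tau,k-1),u(\tau',k-1))$. By Theorem \ref{kirillov}, and because induction does not increase $d$, there is a unitary operator $T$ from $u(\tau,k)$ to $u(\tau',k)$ with $\dfc_{P_n}(T)\leq\varepsilon$.

Let $v=e_nx$ be a vector which is not proportional to $e_n$, and let $P(v)=x^{-1}P_nx$ be its stabiliser. The operator $T_v=x^{-1}\cdot T$ satisfies $\dfc_{P(v)}(T_v)\leq\varepsilon$. The group $P_n\cap P(v)$ is conjugate to $D_n$, so (\ref{near}) gives $\|T-cT_v\|\leq8n\varepsilon$ for some $c$ of absolute value one. Therefore $\dfc_{P(v)}(T)\leq(16n+1)\varepsilon$.

Given $g\in G_n$, choose $v$ proportional neither to $e_n$ nor to $e_ng$. Some element of $P(v)$ sends $e_n$ to $e_ng$, so $g$ belongs to $P_nP(v)$. Hence $\|g\cdot T-T\|\leq(16n+2)\varepsilon$.
\end{proof}

The next result shows that parabolic induction cannot bring two distant generic representations close together.

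\begin{prop}\label{cancel}
Let $\tau$ and $\tau'$ be as above, and let $\rho$ be an irreducible unitary representation of $G_{n-m}$, with $n\geq m$. Then
$$d_\gamma(\tau,\tau')\leq8m(8n+1)\,d(\tau\times\rho,\tau'\times\rho).$$
\end{prop}

\begin{proof}
For a non zero vector $v=e_ma$ of $F^m$, with $a\in G_m$, put $U_v=a^{-1}\cdot U$. This is well defined because $P_m$ fixes $U$. It is strongly continuous in $v$, and
$$U_{va^{-1}}=a\cdot U_v,\qquad\sup_{v,v'}\|U_v-U_{v'}\|=\dfc_{G_m}(U).$$
For a non zero $w\in F^n$ and $g\in G_n$, let $v(w,g)\in F^m$ consist of the first $m$ coordinates of $wg^{-1}$. It is non zero for almost all $g$. If $q$ is block upper triangular with diagonal blocks $a\in G_m$ and $b\in G_{n-m}$, then $v(w,qg)=v(w,g)a^{-1}$. So the formula
$$(U^wf)(g)=(U_{v(w,g)}\otimes1)f(g)$$
defines a unitary operator from $\tau\times\rho$ to $\tau'\times\rho$. One has $x\cdot U^w=U^{wx^{-1}}$ for $x\in G_n$. In particular $P_n$ fixes $U^{e_n}$.

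The norm of $U^{e_n}-U^{e_{n-1}}$ is the essential supremum of $\|U_{v(e_n,g)}-U_{v(e_{n-1},g)}\|$. This function of $g$ is lower semicontinuous on the open set where it is defined, so its essential supremum is its supremum. Every pair of independent vectors of $F^m$ has the form $(v(e_n,g),v(e_{n-1},g))$, and these pairs are dense because $m\geq2$. We conclude that
$$\dfc_{G_m}(U)=\|U^{e_n}-U^{e_{n-1}}\|\leq\dfc_{G_n}(U^{e_n}).$$

Let $T$ be any unitary operator from $\tau\times\rho$ to $\tau'\times\rho$. The first representation is irreducible by Theorem \ref{dual}. So (\ref{near}) for $L=P_n$ gives $\|U^{e_n}-cT\|\leq4n\dfc_{G_n}(T)$ with $|c|=1$. Thus $\dfc_{G_n}(U^{e_n})\leq(8n+1)\dfc_{G_n}(T)$, and it remains to apply Proposition \ref{gen}.
\end{proof}

We can now prove the principal result.

\begin{thm}\label{main}
For every $n$ there is a constant $C_n$, independent of $F$, with the following property. If $\pi$ and $\pi'$ are irreducible unitary representations of $G_n$, with generic components $\tau_k$ and $\tau'_k$, then
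$$\boxed{C_n^{-1}\max_k d_\gamma(\tau_k,\tau'_k)\leq d(\pi,\pi')\leq C_n\max_k d_\gamma(\tau_k,\tau'_k).}$$
\end{thm}

\begin{proof}
We write $\ll$ for an inequality up to a constant depending only on $n$.

The upper bound is trivial if the maximum is $2$. Otherwise $\tau_k$ and $\tau'_k$ have the same degree $n_k$ and the same central character for all $k$. They are equal if $n_k\leq1$. If $n_k\geq2$, Propositions \ref{gen} and \ref{speh} give $d(u(\tau_k,k),u(\tau'_k,k))\ll d_\gamma(\tau_k,\tau'_k)$. We conclude by (\ref{product}).

We prove the lower bound by induction on $n$, the case $n=0$ being empty. As $d_\gamma\leq2$, we may suppose that $\varepsilon=d(\pi,\pi')$ is smaller than any fixed positive constant depending on $n$. Proposition \ref{adduced} and the induction hypothesis, applied to $\pi^-$ and $\pi'^-$, give
$$d_\gamma(\tau_k,\tau'_k)\ll\varepsilon\qquad\text{for }k\geq2.$$
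In particular these numbers are less than $2$, so $\tau_k$ and $\tau'_k$ have the same degree and central character for $k\geq2$. The central characters of $\pi$ and $\pi'$ agree because $\varepsilon<\sqrt3$. Hence $\tau_1$ and $\tau'_1$ also have the same degree and central character, and we are done if this degree is at most $1$.

Otherwise write $\pi=\tau_1\times\rho$ and $\pi'=\tau'_1\times\rho'$, where $\rho$ and $\rho'$ collect the factors of length at least $2$. The upper bound gives $d(\rho,\rho')\ll\varepsilon$. By (\ref{product}) and the triangle inequality, $d(\tau_1\times\rho,\tau'_1\times\rho)\ll\varepsilon$. Proposition \ref{cancel} then gives $d_\gamma(\tau_1,\tau'_1)\ll\varepsilon$.
\end{proof}

\begin{rem}
By Proposition \ref{gen}, $d_\gamma(\tau,\tau')=0$ implies that $\tau$ and $\tau'$ are equivalent. So $d$ is a true distance on the unitary dual of $G_n$. Corollary \ref{regular} will show that it is not one on reducible representations.
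\end{rem}

\section{Rigid representations of $GL(n)$}

\subsection{The uniform topology of the unitary dual}

By Theorem \ref{main}, a sequence of irreducible unitary representations converges for $d$ if and only if each of its generic components converges for $d_\gamma$. In this subsection we express the latter condition in terms of inducing data. For this we need to know how gamma factors vary, uniformly in $\sigma$.

\begin{LM}\label{logder}
For each $j\geq1$ there is a real function $\ell$ on $\Temp(G_j)$ with the following property. If $\delta$ is a square integrable representation of $G_r$ and $\Omega$ is a compact subset of the strip $0<\re s<1$, then
$$\frac{\partial}{\partial s}\log\gamma(s,\delta\times\sigma,\psi)=r\,\ell(\sigma)+O(1),$$
uniformly for $s\in\Omega$ and $\sigma\in\Temp(G_j)$.
\end{LM}

\begin{proof}
Suppose that $F$ is $p$-adic, with residue field of cardinality $q$. Let $\phi_\delta$ and $\phi_\sigma$ be the Langlands parameters. The function $L(s,\delta\times\sigma)$ is a product of at most $rj$ factors $(1-aq^{-s})^{-1}$ with $|a|\leq1$, and so is the dual one. So the $L$-factors contribute $O(1)$. The Artin and Swan conductors of $\phi_\delta\otimes\phi_\sigma$ differ by at most $rj$, so the $\epsilon$-factor contributes $-\Sw(\phi_\delta\otimes\phi_\sigma)\log q+O(1)$.

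Let $b$ be the ramification break of $\phi_\delta$, and let $\xi$ be an irreducible constituent of the restriction of $\phi_\sigma$ to the Weil group. If the break of $\xi$ exceeds $b$, then $\Sw(\phi_\delta\otimes\xi)=r\Sw(\xi)$. If it does not, both numbers lie between $0$ and $rjb$. So we can take $\ell(\sigma)=-\Sw(\phi_\sigma)\log q$.

Suppose now that $F$ is archimedean, and put $\Gamma_{\mathbb{R}}(s)=\pi^{-s/2}\Gamma(s/2)$. The $\epsilon$-factor contributes a constant. We can write
$$L(s,\sigma)=\prod_{b=1}^{j[F:\mathbb{R}]}\Gamma_{\mathbb{R}}(s+\mu_b),\qquad L(s,\delta\times\sigma)=\prod_{a=1}^r\prod_{b=1}^{j[F:\mathbb{R}]}\Gamma_{\mathbb{R}}(s+\mu_{a,b}),$$
where all the shifts have non negative real part, and $|\mu_{a,b}-\mu_b|$ is bounded in terms of $\delta$. This is read on tensor products of irreducible representations of the Weil group, where the continuous parameters are added and the discrete ones are added or subtracted. The dual factor has the complex conjugate shifts. On a half plane $\re z\geq\eta>0$, the logarithmic derivative of $\Gamma_{\mathbb{R}}$ is $\frac12\log(1+|z|)+O(1)$. So we can take $\ell(\sigma)=-\sum_b\log(1+|\mu_b|)$.
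\end{proof}

For $\tau$ as in (\ref{generic}) and $\lambda\in\mathbb{C}^t$, put $\tau_\lambda=\delta_1\nu^{\alpha_1+\lambda_1}\times\dots\times\delta_t\nu^{\alpha_t+\lambda_t}$.

\begin{thm}\label{topology}
A sequence $\tau^j$ of generic irreducible unitary representations converges to $\tau$ for $d_\gamma$ if and only if, for $j$ large, one can write $\tau^j=\tau_{\lambda^j}$ with
$$\boxed{\lambda^j\to0\qquad\text{and}\qquad r_1\lambda^j_1+\dots+r_t\lambda^j_t=0.}$$
\end{thm}

\begin{proof}
We may suppose that the degree $m$ of $\tau$ is at least $2$. Let $\lambda$ be small, with $\sum r_i\lambda_i=0$. Then $\tau_\lambda$ and $\tau$ have the same central character. Integrate the estimate of Lemma \ref{logder} from $1/2+\alpha_i$ to $1/2+\alpha_i+\lambda_i$, and sum over $i$. The terms containing $\ell(\sigma)$ cancel, and we get
$$\gamma(1/2,\tau_\lambda\times\sigma,\psi)/\gamma(1/2,\tau\times\sigma,\psi)=\exp(O(\|\lambda\|))$$
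uniformly in $\sigma$. So the condition is sufficient.

Conversely, suppose that $d_\gamma(\tau^j,\tau)$ tends to zero. By Proposition \ref{gen}, for $j$ large we can realise $\tau^j$ on the space of $\tau$, in such a way that $\|\tau^j-\tau\|$ tends to zero. Let $K$ be a maximal compact subgroup of $G_m$. The projections of $\tau^j$ and $\tau$ attached to a given finite set of $K$-types are eventually at distance less than $1$, so they have the same finite rank. It follows that $\operatorname{tr}\tau^j(f)$ tends to $\operatorname{tr}\tau(f)$ for every test function $f$ which is $K$-finite on both sides.

Applying this to $z*f$, with $z$ in the Bernstein centre or in the centre of the enveloping algebra, we see that the infinitesimal characters converge. Hence every subsequence has a further subsequence of the form $\tau^j=\delta'_1\nu^{\mu^j_1}\times\dots\times\delta'_{t'}\nu^{\mu^j_{t'}}$, where the square integrable representations $\delta'_i$ are fixed and $\mu^j$ tends to some $\mu\in\mathbb{C}^{t'}$.

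Induced characters depend continuously on the parameter, so the product of the $\delta'_i\nu^{\mu_i}$ has the same character as $\tau$. It is therefore irreducible and equivalent to $\tau$. By the Langlands classification, the $\delta'_i\nu^{\mu_i}$ are the $\delta_i\nu^{\alpha_i}$ up to order. As the initial subsequence was arbitrary, we can write $\tau^j=\tau_{\lambda^j}$ for all large $j$, with $\lambda^j\to0$. Finally, the equality of the central characters says that $|\ |^{\sum r_i\lambda_i^j}$ is trivial. For $\lambda^j$ small, this forces $\sum r_i\lambda_i^j=0$.
\end{proof}

Let $n\geq2$, and let $Y$ be the set of irreducible tempered representations of $G_n$ with trivial central character. Theorems \ref{main} and \ref{topology} show that $d$ defines on $Y$ its usual topology, that of the inducing data. This has the following consequence, in the spirit of the Weyl-von Neumann theorem.

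\begin{cor}\label{regular}
Let $Y_0$ be a countable dense subset of $Y$. The regular representation of $PGL(n,F)$ is at uniform distance zero from $\bigoplus_{y\in Y_0}y\otimes\ell^2$, to which it is not equivalent.
\end{cor}

\begin{proof}
By the Plancherel theorem, both representations have the form $\int_Yy\otimes\ell^2\,d\mu(y)$, for a measure $\mu$ of full support. This measure is atomic for the second one only, so they are not equivalent.

Let $\varepsilon>0$, and let $(y_i)$ be a maximal family in $Y$ with mutual distances at least $\varepsilon$. It is countable because $Y$ is separable. Choose a Borel partition $(Y_i)$ of $Y$ such that $Y_i$ lies between the open balls with centre $y_i$ and radii $\varepsilon/2$ and $\varepsilon$. Each $Y_i$ has positive measure.

The defect can be computed on a countable dense subset of $G_n$, so it is a Borel function of $y$ and of the operator. By von Neumann's selection theorem, there is a $\mu$-measurable field of unitary operators from $y\in Y_i$ to $y_i$, all of defect less than $\varepsilon$. Integrating it, we see that each of our two representations is within $\varepsilon$ of $\bigoplus_iy_i\otimes\ell^2$.
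\end{proof}

\subsection{The rigidity criterion}

In \cite{BOT}, groups carry no topology, and $\pi$ is compared with all homomorphisms to the unitary group of its space. The following lemma reduces this to a question about the unitary dual.

\begin{LM}\label{automatic}
Let $\pi$ be an irreducible unitary representation of $G_n$ on $H$. Let $\pi'$ be a homomorphism of abstract groups from $G_n$ to the unitary group of $H$, with $\|\pi-\pi'\|<1/(8n)$. Then $\pi'$ is continuous and irreducible.
\end{LM}

\begin{proof}
Put $\varepsilon=\|\pi-\pi'\|$. The upper triangular subgroup $B$ is solvable, hence amenable as a discrete group. Averaging $\pi'(b)\pi(b)^{-1}$ over $B$ gives an operator which intertwines the two restrictions to $B$ and is within $\varepsilon$ of the identity. It is invertible, so $\pi'$ is continuous on $B$. The same holds on ${}^tB$. Hence $\pi'$ is continuous on the open cell ${}^tN_nB$, and therefore on $G_n$.

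An orthogonal projection which commutes with $\pi'$ has defect at most $2\varepsilon$ with respect to $\pi$. By Lemma \ref{unique}, it is within $4n\varepsilon<1/2$ of a scalar. So it is $0$ or $1$.
\end{proof}

\begin{thm}\label{rigid}
For an irreducible unitary representation $\pi$ of $G_n$, the following conditions are equivalent.
\begin{description}
\item[a)] The representation $\pi$ is rigid.
\item[b)] The representation $\pi$ is strongly rigid.
\item[c)] One has $\pi=u(\delta_1,k_1)\times\dots\times u(\delta_t,k_t)$, with the $\delta_i$ square integrable and the $k_i$ pairwise distinct.
\end{description}
\end{thm}

\begin{proof}
By Lemma \ref{automatic}, condition a) means that $\pi$ is isolated for $d$ in the unitary dual. Condition c) means that each generic component of positive degree has only one factor in (\ref{generic}). In that case, the linear relation of Theorem \ref{topology} forces $\lambda^j=0$, so $\pi$ is isolated by Theorem \ref{main}.

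Suppose that some generic component $\tau$ has at least two factors. If $\tau$ is tempered, take $\lambda=(is/r_1,-is/r_2,0,\dots,0)$. If it is not, put a pair $\delta\nu^\alpha\times\delta\nu^{-\alpha}$ in the first two places and take $\lambda=(s,-s,0,\dots,0)$. For small $s>0$, the representation $\tau_\lambda$ is generic, unitary and not equivalent to $\tau$. It converges to $\tau$ for $d_\gamma$ as $s$ tends to zero. By Theorems \ref{dual} and \ref{main}, $\pi$ is not isolated. So a) and c) are equivalent.

Condition b) implies a) by definition. Conversely, suppose that $\pi$ is rigid and that $\|\pi-\pi'\|$ is small. Then $\pi'=T\pi T^{-1}$ for some unitary operator $T$, whose defect with respect to $\pi$ is $\|\pi-\pi'\|$. By (\ref{near}), after multiplying $T$ by a scalar of absolute value one, we have $\|T-1\|\leq4n\|\pi-\pi'\|$.
\end{proof}

\begin{rem}
For $F=\mathbb{C}$, the rigid representations are those induced from a unitary character of a parabolic subgroup whose blocks have pairwise distinct sizes. For any $F$ and $n\geq3$, the representations induced from unitary characters of the parabolic subgroup of type $(n-1,1)$ are rigid, although they move continuously for the Fell topology with a fixed central character.
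\end{rem}

\begin{concl}
Theorems \ref{main}, \ref{topology} and \ref{rigid} determine the uniform distance on the unitary dual of $G_n$ up to constants, its topology, and its isolated points. The deformations that can be drawn from \cite{KS} and \cite{St} are instances of the sufficient condition in Theorem \ref{topology}, and we have shown that this condition accounts for all deformations. We made no attempt to optimise $C_n$. The upper bound of Theorem \ref{main} remains valid after restriction to any subgroup, but we do not know whether the lower bound survives restriction to a lattice.
\end{concl}

\section{Appendix. Speh representations and the stabiliser of two vectors}\label{appendix}

This section computes the restriction of $u(\tau,k)$ to $D_n$, using only Theorem \ref{kirillov}. The result is a Hilbert space form, for two vectors, of the passage between the Zelevinsky and Shalika models which Lapid and Mao carried out for $p$-adic fields in \cite{LM}. For archimedean $F$ and $\tau$ of degree two, such models go back to \cite{St} and \cite{SS}. The proof is by the usual exchange of roots.

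\subsection{Preliminary results}

For $i<j$, let $C(j,i)$ be the group of matrices which differ from the identity only in the first $i$ entries of the $j$-th column. Thus $M_n=C(n-1,n-2)C(n,n-2)$ and $D_n=P_{n-1}\ltimes C(n,n-2)$.

We write $J$ for inflation from $P_{n-1}$ to $D_n$. For every $n$, the transposition of the last two coordinates normalises $D_n$, and we write $\iota$ for its action on the representations of $D_n$. For a representation $\kappa$ of $D_{n-1}$, we put
$$\Theta_0(\kappa)=\Ind_{D_{n-1}C(n,n-2)}^{D_n}\big(\kappa\otimes\psi(x_{n-2,n})\big),\qquad\Theta=\Theta_0\,\iota.$$

\begin{LM}\label{restriction}
If $\sigma$ is a representation of $G_{n-1}$, then $\Psi(\sigma)|_{D_n}=J(\sigma|_{P_{n-1}})$. If $n\geq3$ and $\rho$ is a representation of $P_{n-1}$, then $\Phi(\rho)|_{D_n}\simeq\Theta(\rho|_{D_{n-1}})$.
\end{LM}

\begin{proof}
The first assertion is clear. For the second, identify $P_{n-1}V_n\backslash P_n$ with $F^{n-1}-\{0\}$, the orbit of $e_{n-1}$ under $G_{n-1}$. Let $s$ be the transposition $(n-2,n-1)$. The group $D_n$ acts through $P_{n-1}$, and the orbit of $e_{n-2}=e_{n-1}s$ is the complement of the line $Fe_{n-1}$, so it has full measure. The stabiliser of $e_{n-2}$ is $D_{n-1}C(n,n-2)$. Conjugating the inducing representation by $s$ gives the representation $\iota(\rho|_{D_{n-1}})\otimes\psi(x_{n-2,n})$ of this stabiliser.
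\end{proof}

\begin{LM}\label{exchange}
One has $\Theta\,\Xi(\kappa)\simeq\Xi\,\Theta(\kappa)$ for every representation $\kappa$ of $D_{n-3}$, and $\Theta J\Phi(\kappa)\simeq\Xi J(\kappa)$ for every representation $\kappa$ of $P_{n-3}$.
\end{LM}

\begin{proof}
The product of the transpositions $(n-3,n-2)$ and $(n-1,n)$ preserves the subgroup and the character which define $\Xi$, and the first of them belongs to $D_n$. Hence $\iota\,\Xi\simeq\Xi\,\iota$ in every degree. It is thus enough to prove
$$\Theta_0\,\Xi(\kappa)\simeq\Xi\,\Theta_0(\kappa)\qquad\text{and}\qquad\Theta_0\,\iota J\Phi(\kappa)\simeq\Xi J(\kappa).$$
Put $R=D_{n-3}$ and $c=1$ in the first case, and $R=P_{n-3}$ and $c=0$ in the second. Let
$$E=C(n-2,n-3)\,C(n-1,n-2)\,C(n,n-2).$$
Let $E_1$ and $E_2$ be the subgroups of $E$ defined by $x_{n-2,n-1}=0$ and by $x_{n-3,n-2}=0$ respectively. On each of them, the formula
$$\theta(x)=\psi(c\,x_{n-4,n-2}+x_{n-3,n-1}+x_{n-2,n})$$
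defines a character fixed by $R$ (the first term is omitted if $c=0$). By induction in stages, in both cases the left hand side is $\Ind_{RE_1}^{D_n}(\kappa\otimes\theta)$ and the right hand side is $\Ind_{RE_2}^{D_n}(\kappa\otimes\theta)$. So it suffices to compare the representations induced to $RE$.

To an element $x$ of $RE$, attach its upper left block of size $n-3$, its diagonal block with indices $n-3$, $n-2$, $n-1$, and the number $c\,x_{n-4,n-2}+x_{n-2,n}$. This defines a homomorphism from $RE$ onto $R\times N_3\times F$. The group $RE_i$ is the inverse image of $R\times H_i\times F$, where $H_1$ and $H_2$ are the maximal abelian subgroups of the Heisenberg group $N_3$ defined by $y_{2,3}=0$ and $y_{1,2}=0$. Hence $\Ind_{RE_i}^{RE}(\kappa\otimes\theta)$ is the inflation of
$$\kappa\otimes\Ind_{H_i}^{N_3}(\psi(y_{1,3}))\otimes\psi.$$
By the Stone-von Neumann theorem, the class of this representation does not depend on $i$.
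\end{proof}

\subsection{Restriction of Speh representations}

\begin{thm}\label{twovectors}
Let $\tau$ be a generic irreducible unitary representation of $G_m$, let $k\geq2$, and put $n=mk$. The restriction of $u(\tau,k)$ to $D_n$ is equivalent to $\Xi^{m-1}(\kappa)$, where $\kappa$ is the inflation of $u(\tau,k-2)$ from $G_{n-2m}$ to $D_{n-2m+2}$.
\end{thm}

\begin{proof}
Apply Theorem \ref{kirillov} to $u(\tau,k)$ and to $u(\tau,k-1)$. With Lemma \ref{restriction}, this gives
$$u(\tau,k)|_{D_n}\simeq\Theta^{m-1}J\big(u(\tau,k-1)|_{P_{n-m}}\big)\simeq\Theta^{m-1}J\,\Phi^{m-1}\Psi(u(\tau,k-2)).$$
By Lemma \ref{exchange}, one has $\Theta^jJ\Phi^j\simeq\Theta^{j-1}\Xi J\Phi^{j-1}\simeq\Xi\,\Theta^{j-1}J\Phi^{j-1}$ for $j\geq1$. Hence $\Theta^{m-1}J\Phi^{m-1}\simeq\Xi^{m-1}J$. Finally, $J\Psi(u(\tau,k-2))$ is the representation $\kappa$.
\end{proof}

\end{document}
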